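\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Exact Regularity and Stable Lattice Quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an aperiodic set of Wang tiles for which any given patch
occurs exactly the same number of times in all supertiles of sufficiently
high level. These tiles satisfy Mi\k{e}kisz's strict boundary condition
for every patch, and the nonperiodic ground state of the associated
lattice gas on $\Z^2$ survives all small perturbations. Stacking the tiles
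gives a nearest-neighbor lattice gas on $\Z^3$ that has, at every
sufficiently low temperature, uncountably many nonperiodic pure phases and
no periodic one. This too persists under small perturbations.
\end{abstract}

\maketitle

\section{Introduction}

The question of whether short-range forces can sustain aperiodic order
arises in statistical mechanics (nonperiodic phases), in tiling theory
(fluctuations of patch counts) and in ergodic optimization (periodicity of
typical ground states); see \cite{M2,Ad,Co}. For lattice gases it takes
the following form.
\\[3mm]
\textbf{Quasicrystal Problem}: Find a lattice gas in dimension at most
three, with finitely many particle types and a translation-invariant
interaction of finite range, whose pure phases at low positive temperature
are nonperiodic.
\smallskip

Aperiodic tiles give nonperiodic ground states \cite{Ra}, but these can be
fragile. For Robinson's tiles they are destroyed by arbitrarily small
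perturbations \cite{MR,GQS}. At positive temperature, van Enter,
Mi\k{e}kisz and Zahradn\'{\i}k \cite{EMZ} obtained nonperiodic Gibbs
states in three dimensions by stacking Thue--Morse sequences, with an
interaction of infinite range. Taati and Mi\k{e}kisz \cite{TM} obtained
them with finite range in four dimensions, using a noise-resistant cellular
automaton. As far as we know, the problem as stated has remained open. We
solve it in dimension three.

Let $\tau$ be a finite set of \emph{Wang tiles}, that is, unit squares
with colored sides. In a configuration $\sigma\in\tau^{\Z^2}$, a bond
between adjacent sites is \emph{violated} if the two tiles disagree on
their common side. A patch is \emph{valid} if it has no violated bond, and
$X$ is the set of valid configurations. For $\sigma\in\tau^{\Z^3}$ we
use the same rule in each horizontal layer, and we call a vertical bond
violated if its two tiles differ. The configurations on $\Z^3$ without
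violated bonds are stacks of identical layers, and we identify them with
the elements of $X$.

In either dimension, a \emph{defect} is an endpoint of a violated bond, and
$D(\sigma)$ is the set of defects. Let $h(\sigma)$ count the violated
bonds from $0$ to the standard basis vectors $e_i$. This is the energy per
site of a nearest-neighbor lattice gas.

Distances are taken in the maximum norm, $B(v,r)$ is the closed ball, and
$T^v$ is the shift. A function has \emph{radius} $r$ if it depends only on
the sites of $B(0,r)$. We write $\|g\|$ for the supremum norm. The norm
$\|\varphi\|_{\rm Lip}$ is the least $b\ge\|\varphi\|$ such that
$|\varphi(\sigma)-\varphi(\sigma')|\le 2^{-r}b$ whenever $\sigma=\sigma'$
on $B(0,r)$.

\subsection*{Exact Regularity}
Barge, Bruin, Jones and Sadun \cite{BBJS} showed that when the rational
cohomology of a one-dimensional substitution tiling space is as small as
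possible, the number of occurrences of a patch between suitable returns is
determined exactly by the return length. They built examples using padding
that equalizes populations of letters. Sadun \cite{Sa} extended exact
regularity to other tiling spaces.

An exact count is a local identity. So if the tiling space is defined by
matching rules, the count remains true in an \emph{arbitrary}
configuration, away from the defects. This is the idea that we exploit,
for the following class of tiles.

\begin{definition}[Balanced Tile Set]
Suppose that each tile of $\tau\neq\emptyset$ has a \emph{position} in
$(\Z/N)^2$, $N\ge2$, which increases by $e_1$ or $e_2$ on passing to a
matching right or upper neighbor. We call $\tau$ \emph{balanced} if there
is a bijection $\Theta$ from $\tau$ onto the set of valid $N\times N$
patches with lower left position $0$, such that:
\begin{enumerate}
\item[(B1)] $\Theta(t)$ and $\Theta(t')$ match along a side exactly when
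$t$ and $t'$ do;
\item[(B2)] if $t$ is the center of a valid $3\times3$ patch $P$, then the
ring of tiles surrounding $\Theta(t)$ in $\Theta(P)$ depends only on $t$;
\item[(B3)] if $t\ne t'$, then $\Theta(t)$ and $\Theta(t')$ differ at two
sites that are at distance at least $4$;
\item[(B4)] the number of copies of each tile in $\Theta^2(t)$ does not
depend on $t$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{exist}
Balanced tile sets exist.
\end{theorem}

\subsection*{The Strict Boundary Condition}
Mi\k{e}kisz \cite{M1,M2} showed that the stability of a nonperiodic ground
state is governed by a \emph{strict boundary condition}: patch counts may
deviate from their expected values only by a multiple of the number of
boundary sites and defects. He gave a model that withstands certain
two-body perturbations, and he discussed the relevance of the condition to
low temperatures. In \cite[\S2.7.2]{Ad}, Sadun asks for matching rules in
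dimension two or three that satisfy the condition, and records that none
were known in the plane even for perfect tilings. The next theorem answers
both questions. Here $\partial\Lambda$ is the set of sites of $\Lambda$
adjacent to its complement.

\begin{theorem}[Strict Boundary Condition]\label{strict}
Let $\tau$ be balanced. Then $X$ is nonempty, no element of $X$ has a
nonzero period, and $X$ carries a unique invariant probability measure
$\mu$. The second rational \v Cech cohomology of its tiling space is $\Q$.
There is a constant $C$ such that
\[
\Bigl|\sum_{v\in\Lambda}g(T^v\sigma)-\mu(g)|\Lambda|\Bigr|
\le C(r+1)^2\|g\|\bigl(|\partial\Lambda|+|D(\sigma)\cap\Lambda|\bigr)
\]
for all $\sigma\in\tau^{\Z^2}$, all finite $\Lambda$, and all $g$ of
radius $r$.
\end{theorem}

\begin{theorem}\label{ground}
Let $\tau$ be balanced. There is an $\epsilon>0$ with the following
property. If $\varphi=\sum_{r\ge0}g_r$, where $g_r$ has radius $r$ and
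$\sum(r+1)^2\|g_r\|\le\epsilon$, then $\mu$ is the only invariant
probability measure on $\tau^{\Z^2}$ that minimizes the mean of
$h+\varphi$.
\end{theorem}

In particular, an open set of Lipschitz energies on $\tau^{\Z^2}$ has no
periodic ground state. By contrast, for shifts in one dimension the ground
state is generically periodic \cite{Co}.

\subsection*{Positive Temperature}
A \emph{pure phase} is an extremal Gibbs measure. It is \emph{periodic} if
it is invariant under a subgroup of $\Z^3$ of finite index.

\begin{theorem}[Stable Quasicrystals]\label{gibbs}
Let $\tau$ be balanced. There are $\epsilon,\beta_0>0$ such that the
following hold for the energy $h+\varphi$ on $\tau^{\Z^3}$ at inverse
temperature $\beta$, whenever $\|\varphi\|_{\rm Lip}\le\epsilon$ and
$\beta\ge\beta_0$.
\begin{enumerate}
\item[(a)] There are an invariant tail event $\G$ and a tail-measurable map
$\pi:\G\to X$, commuting with translations, such that every
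translation-invariant Gibbs measure $\nu$ satisfies
\[
\nu(\G)=1,\qquad \pi_*\nu=\mu,\qquad
\nu\bigl(\sigma_0\ne\pi(\sigma)_0\bigr)\le e^{-\beta/100}.
\]
\item[(b)] No pure phase is periodic.
\item[(c)] There are uncountably many pure phases that are singular to all
of their translates by non-vertical vectors.
\end{enumerate}
\end{theorem}

Taking $\varphi=0$ solves the Quasicrystal Problem. Two independent copies
of this model, stacked along different axes, have Gibbs states with no
nonzero period at all. We claim nothing about positive temperature in the
plane, and our tile set is very large.

\subsection*{Organization of the paper}
Section~\ref{sec:back} collects background. In Section~\ref{sec:erp} we
establish exact regularity and prove Theorems~\ref{strict}
and~\ref{ground}. Section~\ref{sec:stack} proves Theorem~\ref{gibbs}. In
Section~\ref{sec:ex} we construct a balanced tile set.

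\section{Background}\label{sec:back}

Until Section~\ref{sec:ex}, $\tau$ is a fixed balanced tile set. A
\emph{$k$-supertile} of type $t$ in a planar configuration is a square on
which the configuration is a translate of $\Theta^k(t)$.

\begin{lemma}\label{compose}
Two $k$-supertiles in a configuration are equal or disjoint. If $\sigma$
is valid on a square $Q$, then $\sigma$ agrees with a translate of
$\Theta^k(P)$, for some valid rectangular patch $P$, on a rectangle in $Q$
that contains every $v$ with $B(v,2N^k)\subset Q$.
\end{lemma}

\begin{proof}
By induction, two overlapping $(k+1)$-supertiles share a $k$-supertile. Its
type is determined, since $\Theta^k$ is injective, and the position of that
type locates it within both. This proves the first claim.

For the second, cut $Q$ along the lines where a coordinate of the position
returns to $0$, discard the incomplete pieces, and replace each $\Theta(t)$
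by $t$. The result is valid by (B1). Doing this $k$ times discards a margin
of width less than $N+\dots+N^k\le2N^k$.
\end{proof}

\begin{lemma}\label{rigid}
Let $r\ge1$. If $\sigma$ and $\sigma'$ are valid on $B(0,10N^2r)$ and agree
there outside $B(0,r)$, then they agree on $B(0,r)$.
\end{lemma}

\begin{proof}
Take the least $k\ge0$ with $N^k\ge r$, so that $N^{k+1}\le N^2r$. In both
configurations, a grid of $(k+1)$-supertiles covers $B(0,8N^{k+1})$. One
supertile of the first grid avoids $B(0,r)$ and contains the site
$(3N^{k+1},0)$. It is also a supertile of $\sigma'$, so the grids coincide.
If two corresponding supertiles had different types, then by (B3) the
configurations would differ at two sites more than $3N^k>2r$ apart. This is
impossible.
\end{proof}

If $u$ is continuous, let $u^{[r]}(\sigma)$ be its minimum over the
configurations that agree with $\sigma$ on $B(0,r)$. Then
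\begin{equation}\label{decomp}
u=\sum_{r\ge0}g_r,\qquad g_0=u^{[0]},\quad g_r=u^{[r]}-u^{[r-1]}.
\end{equation}
Here $g_r$ has radius $r$. For $r\ge1$, $\|g_r\|$ is at most the largest
variation of $u$ among configurations that agree on $B(0,r-1)$.

We use the following standard facts about a Lipschitz energy
$\psi$ on $\tau^{\Z^3}$, see \cite{Ge,Ke}. Translation-invariant Gibbs
measures exist. Every Gibbs measure is a mixture of pure phases, and pure
phases are trivial on tail events. The pressure
\[
P(-\beta\psi)=\lim_{M\to\infty}M^{-3}\log
\sum_{\sigma\in\tau^{(\Z/M)^3}}
\exp\Bigl(-\beta\sum_{v\in(\Z/M)^3}\psi(T^v\sigma)\Bigr)
\]
exists, where configurations on the torus are extended periodically. It is
the maximum of $\operatorname{entropy}(\nu)-\beta\nu(\psi)$ over invariant
measures, and every invariant Gibbs measure $\nu$ attains the maximum.
Consequently, for such $\nu$ and every Lipschitz $\chi$,
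\begin{equation}\label{tangent}
\nu(\chi)\le P(-\beta\psi+\chi)-P(-\beta\psi).
\end{equation}

\section{Exact Regularity}\label{sec:erp}

Given $r\ge1$, let $k$ be least with $N^{k-1}\ge r$, so that
$N^{k+2}\le N^4r$. Call a $(k+2)$-supertile \emph{$r$-good} if the
configuration is valid within distance $3N^{k+2}$ of it. By
Lemma~\ref{compose}, the $r$-good supertiles are disjoint, and $v$ lies in
one if $B(v,4N^4r)$ contains no defect. Whether $v$ lies in one can be read
from that ball.

\begin{proposition}[Exact Regularity]\label{erp}
For each $g$ of radius $r\ge1$ there is a number $\mu(g)$ such that
$\sum_{v\in Q}g(T^v\sigma)=\mu(g)|Q|$ for every configuration $\sigma$ and
every $r$-good supertile $Q$ of $\sigma$.
\end{proposition}

\begin{proof}
By Lemma~\ref{compose}, each of the $k$-supertiles that make up $Q$ is the
center of $\Theta^k(P)$ for a valid $3\times3$ patch $P$. By (B2), its type
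determines $\sigma$ within distance $N^{k-1}\ge r$ of it. The sum of $g$
over this $k$-supertile therefore depends only on its type. By (B4), the
number of $k$-supertiles of each type is the same for all $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{strict}]
The patches $\Theta^k(t)$ are valid, so $X\ne\emptyset$. Each $x\in X$ has
a unique grid of $k$-supertiles, so its periods lie in
$\bigcap_kN^k\Z^2=\{0\}$. By Proposition~\ref{erp}, averages of $g$ over
large squares converge to $\mu(g)$ uniformly on $X$. Hence there is exactly
one invariant measure, and $\mu(g)$ is the integral of $g$.

The top rational cohomology is the space of locally constant rational
functions on $X$, modulo sums of functions $f\circ T^{e_i}-f$ with $f$ of
the same kind. If $g$ is rational, so is $\mu(g)$. Moving the values of
$g-\mu(g)$ along a fixed spanning tree of each good supertile to its corner
exhibits $g-\mu(g)$ as such a sum. Thus $\mu$ identifies the cohomology
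with $\Q$.

Finally, the $(r+1)$-good supertiles contained in $\Lambda$ contribute
nothing to the left side of the inequality. Every other site of $\Lambda$
contributes at most $2\|g\|$, and lies within $4N^4(r+1)$ of
$\partial\Lambda\cup(D(\sigma)\cap\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ground}]
Let $\nu$ be invariant. Integrate the inequality of Theorem~\ref{strict}
and let $\Lambda$ be a large square. Since
$\nu(0\in D(\sigma))\le2\nu(h)$, we obtain
\[
|\nu(g_r)-\mu(g_r)|\le2C(r+1)^2\|g_r\|\,\nu(h).
\]
With $\epsilon=1/(4C)$ this gives
$\nu(h+\varphi)\ge\mu(h+\varphi)+\nu(h)/2$. If $\nu(h)=0$, then $\nu$ is
carried by $X$ and equals $\mu$.
\end{proof}

\section{Stacks at Low Temperature}\label{sec:stack}

A loop of defects can change the tiling over a large region. Thermal
fluctuations might favor the changed region, and so pay for the loop. Exact
regularity limits this gain to a multiple of the number of defects. To make
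use of this, we sum out the defects one scale at a time. The hierarchy of
islands below goes back to G\'acs \cite{Ga}, see also \cite{DRS}. The way
we count them is in the spirit of Fr\"ohlich and Spencer \cite{FS}.

Put $a=20N^2$, $L=100a$ and $L_k=L^k$. For $k\ge1$, a \emph{$k$-island} of
a set $D$ of sites is a nonempty $S\subset D$ with
\[
\operatorname{diam}S\le L_k,\qquad \dist(S,D\setminus S)>aL_k.
\]
Its \emph{anchor} $v$ is its lexicographically first site, and its
\emph{box} is $B(v,L_k)$. A set is \emph{$k$-clean} if it has no $j$-island
with $1\le j\le k$. We apply these terms to a configuration through its set
of defects.

\begin{lemma}\label{erase}
Let $S$ be a $k$-island of $\sigma$. There is a unique configuration that
agrees with $\sigma$ outside the box of $S$ and has no defect in the box.
Its set of defects is $D(\sigma)\setminus S$.
\end{lemma}

\begin{proof}
A site that is not a defect carries the same tile as the site below it,
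which gives uniqueness. The layers just below and just above the box are
valid within horizontal distance $(a-1)L_k$ of the anchor. In that range
they agree on every column that misses the box, since those columns have no
defects nearby. By Lemma~\ref{rigid} they agree on the remaining columns.
Fill the box with copies of this common layer.
\end{proof}

We call this operation \emph{erasing} $S$. Distinct $k$-islands are more
than $aL_k$ apart, so they can be erased simultaneously. Put
$\sigma^{(0)}=\sigma$, and obtain $\sigma^{(k)}$ by erasing all $k$-islands
of $\sigma^{(k-1)}$. Any $j$-island with $j\le k$ that is present after this
step was present before it, so $\sigma^{(k)}$ is $k$-clean. The map
$\sigma\mapsto\sigma^{(k)}$ commutes with translations. Its value at $v$
depends only on $B(v,2aL_k)$, because step $j$ has range at most
$(a+3)L_j$.

Fix $K\ge0$. We now work on the torus $\T=(\Z/M)^3$, where $M$ is a
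multiple of $L_{K+2}$, and consider levels $k\le K$. All constants will
depend only on $\tau$. A \emph{$j$-cube} is a cube of the standard grid of
mesh $L_j$.

\begin{lemma}\label{count}
A nonempty $k$-clean set $D$ with $s$ sites has $s\ge2^k$ and meets at most
$2^{3-k}s$ of the $(k+1)$-cubes. Given $s$ and the set of those cubes,
there are at most $C_1^s$ possibilities for $D$.
\end{lemma}

\begin{proof}
Let $n_j$ be the largest size of a subset of $D$ whose mutual distances
exceed $L_j/2$. If $1\le j\le k$, every $v\in D$ has a partner in $D$ at a
distance in $(L_j/2,(a+1)L_j]$. Otherwise $D\cap B(v,L_j/2)$ would be a
$j$-island. Adding partners to a set that realizes $n_{j+1}$ shows that
$n_j\ge2n_{j+1}$. Thus $1\le n_j\le2^{1-j}s$ for $1\le j\le k+1$.

By maximality, $n_j$ balls of radius $L_j/2$ cover $D$, so $D$ meets at most
$8n_j$ of the $j$-cubes. For $j=k+1,\dots,1$, specify which $(j-1)$-cubes
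inside the occupied $j$-cubes are occupied. There are at most
$\prod_j2^{8L^3n_j}\le2^{16L^3s}$ ways to do so.
\end{proof}

A \emph{$k$-excitation} is a pair $\gamma=(S,\xi)$, where $S$ is a nonempty
$(k-1)$-clean set of diameter at most $L_k$, and $\xi\in\tau^S$. Its anchor
and box are defined as for islands. We say that $\gamma$ \emph{fits} a
configuration $y$ if $\dist(S,D(y))>aL_k$ and there is a configuration
$y+\gamma$ that equals $y$ outside the box, equals $\xi$ on $S$, and has
defect set $D(y)\cup S$.

Going up the columns of the box, on which $y$ is constant, we see that
$(y+\gamma)_v$ is determined by $\gamma$ and $y_v$. By Lemma~\ref{count},
$|S|\ge2^{k-1}$, and there are at most $2^{27}(C_1|\tau|)^s$ excitations
with a given anchor and $|S|=s$.

A family $\Gamma$ of $k$-excitations is \emph{permitted} for $y$ if its
members fit $y$ and their sets $S$ are more than $aL_k$ apart. Suppose that
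$y$ is $k$-clean. Then the $(k-1)$-clean configurations that become $y$
when their $k$-islands are erased are exactly the $y+\Gamma$, each for a
unique permitted $\Gamma$.

The next lemma is where exact regularity enters.

\begin{lemma}\label{insert}
There is a constant $C_2$ with the following property. Let $g$ have radius
$r$, and put $G(y)=\sum_{v\in\T}g(T^vy)$. There is a number $c(g)$ such
that
\begin{align}
\bigl|G(y)-c(g)|\T|\bigr|&\le C_2(r+1)^3\|g\|\,|D(y)|,\label{global}\\
|G(y+\gamma)-G(y)|&\le C_2(r+1)^3\|g\|\,|S|\label{local}
\end{align}
for all $y$ and all excitations $\gamma=(S,\xi)$ that fit $y$.
\end{lemma}

\begin{proof}
Regard $y$ as a periodic configuration on $\Z^3$. Let $\bar g$ be the planar
function obtained by evaluating $g$ on stacks, and put $c(g)=\mu(\bar g)$.
Let $\bar y$ be the layer of $y$ through $0$. Let $I(y)$ be $1$ if $0$ lies
in an $(r+1)$-good supertile of $\bar y$, and $0$ otherwise. Define
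\[
\hat g(y)=g(y)-c(g)-I(y)\bigl(\bar g(\bar y)-c(g)\bigr).
\]
By Proposition~\ref{erp}, the last term has average zero over each layer.
Hence $\sum_{v\in\T}\hat g(T^vy)=G(y)-c(g)|\T|$. The function $\hat g$ has
radius $\rho=4N^4(r+1)$, is bounded by $4\|g\|$, and vanishes if $B(0,\rho)$
contains no defect. This proves \eqref{global}.

Only sites within $\rho$ of the box of $\gamma$ contribute to
\eqref{local}. If $\rho\ge L_k$, there are at most $(4\rho+1)^3$ of them.
If $\rho<L_k$, they are farther than $\rho$ from $D(y)$, so only those
within $\rho$ of $S$ contribute.
\end{proof}

Say that a function $u$ has \emph{$k$-size at most $b$} if
$u=\sum_{r\ge0}g_r$, where $g_r$ has radius $r$ and
\[
\sum_r(r+1)^3e^{4r/L_k}\|g_r\|\le b.
\]
Such a bound also holds for the $(k+1)$-size. By \eqref{decomp}, we can
choose $\epsilon$ so that every $\varphi$ with
$\|\varphi\|_{\rm Lip}\le\epsilon$ has $1$-size at most $1/(8C_2)$. Let
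$H(y)$ be the number of violated bonds on $\T$, so that
$H(y)\ge|D(y)|/2$. For $k$-clean $y$, put
\[
W_k(y)=\sum_{\sigma:\ \sigma^{(k)}=y}
\exp\Bigl(-\beta\sum_{v\in\T}(h+\varphi)(T^v\sigma)\Bigr).
\]

\begin{proposition}\label{renorm}
There is a $\beta_0$, depending only on $\tau$, such that the following
holds for $\beta\ge\beta_0$ and $0\le k\le K$. There is a function $u_k$ on
$\tau^{\T}$, of $(k+1)$-size at most $(2-2^{-k})\beta/(8C_2)$, such that
for all $k$-clean $y$,
\[
W_k(y)=e^{-\beta H(y)+U_k(y)},\qquad\text{where }
U_k(y)=\sum_{v\in\T}u_k(T^vy).
\]
\end{proposition}

\begin{proof}
Take $u_0=-\beta\varphi$, and suppose that $u_{k-1}=\sum g_r$ has been
found. Its $k$-size is at most $\beta/(4C_2)$. Put
$E=\beta H-U_{k-1}$. For any configuration $y$ and any $k$-excitation
$\gamma=(S,\xi)$, put
\[
w(\gamma,y)=e^{E(y)-E(y+\gamma)}
\]
if $\gamma$ fits $y$, and $w(\gamma,y)=0$ otherwise. Inserting $\gamma$
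raises $H$ by at least $|S|/2$. By \eqref{local}, it changes $U_{k-1}$ by at
most $\beta|S|/4$. Hence $w(\gamma,y)\le e^{-\beta|S|/4}$.

Let $\delta$ be the distance from the anchor to the nearest site at which
$y$ and another configuration $y'$ differ. Suppose that $\delta>2aL_k$.
Then $\gamma$ fits both or neither. If it fits both, the changes in $H$ and
in the terms $g_r$ with $r\le\delta/4$ are the same for $y$ and $y'$. By
\eqref{local}, the other terms contribute at most
$\frac\beta4|S|e^{-\delta/L_k}$ to each exponent. So, for every $\delta$,
\[
|w(\gamma,y)-w(\gamma,y')|\le
(e^{2a}+\beta|S|)\,e^{-\beta|S|/4}e^{-\delta/L_k}.
\]
Put $z_k=e^{-\beta2^k/16}$ and sum over the excitations with a given
anchor. Our count of excitations shows that, if $\beta_0$ is large, then
for every $k$
\begin{equation}\label{weights}
\sum_\gamma w(\gamma,y)\le z_k,\qquad
\sum_\gamma|w(\gamma,y)-w(\gamma,y')|\le z_ke^{-\delta/L_k}.
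\end{equation}

For any $y$ and $0<\lambda\le1$, give each permitted family $\Gamma$ the
weight $\lambda^{|\Gamma|}e^{E(y)-E(y+\Gamma)}$. Let $Z(y,\lambda)$ be the
total weight and $\mathbb P_{y,\lambda}$ the resulting probability. Let
$\Gamma_v$ be the member anchored at $v$, or $\emptyset$ if there is none.
Condition on the other members, and let $\tilde y$ be the result of
inserting them in $y$. Then $\Gamma_v=\emptyset$ has relative weight $1$,
and $\Gamma_v=\gamma$ has relative weight $\lambda w(\gamma,\tilde y)$.
Thus
\[
f(y)=\int_0^1\mathbb P_{y,\lambda}(\Gamma_0\ne\emptyset)
\frac{d\lambda}{\lambda}
\]
satisfies $0\le f\le z_k$. Differentiating $\log Z$ in $\lambda$ gives
$\log Z(y,1)=\sum_vf(T^vy)$. For $k$-clean $y$ we have
\[
W_k(y)=\sum_\Gamma W_{k-1}(y+\Gamma)=e^{-E(y)}Z(y,1).
\]
So we take $u_k=u_{k-1}+f$, and it remains to bound the size of $f$.

We use Dobrushin's comparison argument \cite{Do}. Let $y=y'$ on $B(0,R)$.
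Consider the Markov chain on pairs $(\Gamma,\Gamma')$, permitted for $y$ and
$y'$ respectively, that picks $v\in\T$ uniformly and resamples $\Gamma_v$
and $\Gamma'_v$ from their conditional laws, optimally coupled. Each
marginal chain is irreducible, so a stationary distribution couples
$\mathbb P_{y,\lambda}$ with $\mathbb P_{y',\lambda}$.

Let $p_v$ be the stationary probability that $\Gamma_v\ne\Gamma'_v$. It
equals the expected total variation distance between the two conditional
laws at $v$. That distance is at most
$\lambda\sum_\gamma|w(\gamma,\tilde y)-w(\gamma,\tilde y')|$. The
configurations $\tilde y$ and $\tilde y'$ can differ only outside $B(0,R)$,
or within $L_k$ of a site $v'$ with $\Gamma_{v'}\ne\Gamma'_{v'}$. Writing
$R_v=\max(R-|v|,0)$, we get from \eqref{weights} that
\[
p_v\le\lambda z_k\Bigl(e^{-R_v/L_k}
+\sum_{v'}e^{1-|v'-v|/L_k}p_{v'}\Bigr).
\]
Since $|R_v-R_{v'}|\le|v-v'|$, the number $\Pi=\max_vp_ve^{R_v/(2L_k)}$
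satisfies $\Pi\le\lambda z_k(1+C_3L_k^3\Pi)$. If $\beta_0$ is large, then
$C_3L_k^3z_k\le1/2$ for all $k$, and so $\Pi\le2\lambda z_k$. Taking $v=0$
and integrating in $\lambda$ gives
\[
|f(y)-f(y')|\le2z_ke^{-R/(2L_k)}.
\]
Now $4/L_{k+1}\le1/(4L_k)$, so by \eqref{decomp} the $(k+1)$-size of $f$ is
at most $C_4L_k^4z_k$. If $\beta_0$ is large, this is at most
$2^{-k}\beta/(8C_2)$ for all $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gibbs}]
Let $\chi_K(\sigma)$ indicate that $0\in D(\sigma^{(K)})$. This function
has finite radius. By Proposition~\ref{renorm} and \eqref{global}, there is
a number $c$, depending on $K$ and $M$, such that
\[
\bigl|\log W_K(y)+\beta H(y)-c|\T|\bigr|\le\beta|D(y)|/4
\]
for all $K$-clean $y$. Wrap an $M\times M$ patch of a tiling around the
torus and stack it. The defects fill $O(M)$ vertical circles, so this
configuration is $K$-clean. Hence
\[
\sum_yW_K(y)\ge e^{c|\T|-O(\beta M^2)}.
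\]

A configuration is determined by its defect set, its values there, and one
layer. We group the $K$-clean configurations by their number $s$ of defects
and the number $j$ of $(K+1)$-cubes that these meet. For large $\beta_0$ we
have $C_1|\tau|e^{-\beta/8}\le e^{-\beta/10}\le1/2$, and
Lemma~\ref{count} gives
\begin{align*}
\sum_yW_K(y)e^{\beta|D(y)|/8}
&\le e^{c|\T|}|\tau|^{M^2}\sum_j\binom{|\T|}{j}
\sum_{s\ge2^{K-3}j}e^{-\beta s/10}\\
&\le2e^{c|\T|}|\tau|^{M^2}\bigl(1+e^{-\beta2^K/80}\bigr)^{|\T|}.
\end{align*}
Let $M\to\infty$. We conclude that adding $\beta\chi_K/8$ to
$-\beta(h+\varphi)$ raises the pressure by at most $e^{-\beta2^K/80}$. By
\eqref{tangent}, every invariant Gibbs measure $\nu$ satisfies
\begin{equation}\label{sparse}
\nu\bigl(0\in D(\sigma^{(K)})\bigr)\le e^{-\beta2^K/80}
\qquad\text{for all }K\ge0.
\end{equation}

Let $\G$ be the set of $\sigma\in\tau^{\Z^3}$ for which
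$\dist(0,D(\sigma^{(k)}))/L_{k+1}\to\infty$. It is invariant, and
$\nu(\G)=1$ by \eqref{sparse} and the Borel--Cantelli lemma. Step $k+1$
changes a site only if $\sigma^{(k)}$ has a defect within $L_{k+1}$ of it.
So on $\G$ the limit $\pi(\sigma)=\lim\sigma^{(k)}$ exists and has no
defects. The map $\pi$ commutes with translations, and therefore
$\pi_*\nu=\mu$. For large $\beta_0$,
\[
\nu\bigl(\sigma_0\ne\pi(\sigma)_0\bigr)\le
\sum_{k\ge0}(2L_{k+1}+1)^3e^{-\beta2^k/80}\le e^{-\beta/100}.
\]

Next, let $\sigma\in\G$, and let $\eta$ differ from $\sigma$ at finitely
many sites. For large $k$, the configurations $\eta^{(k)}$ and
$\sigma^{(k)}$ agree outside $B(0,L_{k+1}/4)$, and $\sigma^{(k)}$ has no
defect in $B(0,2aL_{k+1})$. If $\eta^{(k)}$ has none there either, the two
are equal. Otherwise its defects in that ball form a $(k+1)$-island whose
box contains $B(0,L_{k+1}/4)$. By Lemma~\ref{erase}, erasing this island
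gives $\sigma^{(k)}$. The other islands of the two configurations are the
same, so in both cases $\eta^{(k+1)}=\sigma^{(k+1)}$. Thus $\G$ and $\pi$
are tail-measurable, which proves (a).

Under a pure phase carried by $\G$, the map $\pi$ is almost surely equal to
some $x\in X$. Under its translate by a non-vertical vector $v$, it equals
$T^vx\ne x$. So the two measures are singular. If a pure phase were
periodic, the average of its finitely many translates would be an invariant
Gibbs measure. The phase would then be carried by $\G$, a contradiction.
This proves (b).

Finally, almost every extremal component of an invariant Gibbs measure is
carried by $\G$. The corresponding tilings $x$ have distribution $\mu$,
which has no atoms. This proves (c).
\end{proof}

\section{The Example}\label{sec:ex}

We now prove Theorem~\ref{exist}. Self-similarity comes from the
fixed-point method of Durand, Romashchenko and Shen \cite{DRS}. To obtain
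(B4), we carry each signal on parallel wires with all possible offsets, as
in dual-rail logic. This plays the role of the padding in \cite{BBJS}.

Let $N=2^\ell$, with $\ell$ large, and let $\Sigma=\Z/8$. Binary expansion
identifies $\Sigma$ with $\{0,1\}^3$, and we also regard single bits as
elements of $\Sigma$. Our tiles are the pairs $(p,d)$, with position
$p=(x,y)\in(\Z/N)^2$ and \emph{data} $d=(d_1,d_2,d_3,d_4)$ in a set
$R_p\subset\Sigma^4$ that is still to be chosen. The left, right, bottom
and top colors are
\[
(p,d_1),\qquad(p+e_1,d_2),\qquad(p,d_3),\qquad(p+e_2,d_4).
\]

\smallskip
\noindent\textbf{Step 1: Diagrams}
\smallskip

Cut the $N\times N$ square into \emph{blocks} of $64\times64$ cells. A
\emph{bar} is a horizontal or vertical run of at least two blocks. A
\emph{diagram} is a set of bars, together with a relation in
$\Sigma\times\Sigma$ for each \emph{crossing}, that is, each block shared
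by a horizontal and a vertical bar. A \emph{solution} gives each bar a
value in $\Sigma$ so that all the relations hold. We require the following.
\begin{itemize}
\item Parallel bars are disjoint, and no end block of a bar is a crossing.
\item No bar runs along a side of the square. The bars that end on a side,
called \emph{ports}, occupy the same rows or columns on opposite sides.
\item No two solutions differ in exactly one bar.
\end{itemize}

A bar consists of $64$ parallel \emph{strands} of cells. Call a side of a
cell \emph{active} if it separates consecutive cells of a strand, or if it
is the outer end of a strand of a port. Let $m(j)\in\Sigma$ be the sum of
the last two octal digits of $j$. A diagram defines sets $R_p$ by three
conditions. Inactive sides carry $0$. Opposite sides that are both active
carry equal data. In a crossing, $(d_1-m(y),d_3-m(x))$ belongs to the
relation of that crossing.

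\begin{lemma}\label{strands}
The valid $N\times N$ patches with lower left position $0$ correspond
bijectively to the solutions. A horizontal bar of value $b$ carries
$b+m(y)$ along its strand in row $y$, and a vertical bar carries $b+m(x)$
along its strand in column $x$.
\end{lemma}

\begin{proof}
A solution clearly gives a valid patch. Conversely, in a valid patch the
data are constant along each strand. Subtract the offsets $m$. When two
bars cross, every strand of one meets every strand of the other. So any
choice of one strand from each bar gives a solution. Changing the choice in
one bar cannot change the solution, so all strands of a bar give the same
value.
\end{proof}

Call a function of $(p,d)$ \emph{even} if the number of tiles on which it
takes each value is the same in all of these patches. Functions of $p$ are
even, and so is any function of an even function.

\begin{lemma}\label{even}
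The function $d$ is even. So is the pair consisting of any one binary digit
of $p$ and either $d_2$ or $d_4$.
\end{lemma}

\begin{proof}
In a block that belongs to no bar, $d=0$. In a crossing, $d=(b,b,b',b')$,
and each $(b,b')\in\Sigma^2$ occurs $64$ times. Suppose that a block
belongs only to a horizontal bar, of value $b$. In each of its columns, the
same sides are active in every cell, and they carry $b+m(y)$. This takes
each value $8$ times. Vertical bars are treated in the same way, so $d$ is
even.

In a column of any block, $d_2$ is either identically $0$ or of the form
$b+m(y)$, and the diagram decides which. A binary digit of $p$ is constant
on this column once we fix a suitable one of the last two octal digits of
$y$. As the other digit varies, $b+m(y)$ takes each value once. The
argument for $d_4$ uses rows.
\end{proof}

\smallskip
\noindent\textbf{Step 2: Circuits}
\smallskip

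Consider a Boolean circuit in which each gate sets one variable equal to a
function of two others, and each variable is attached to a gate. Draw a
vertical bar for each variable and a horizontal bar for each gate, crossing
all the vertical ones. Suppose that a variable is the $i$-th of the three
attached to a gate. The relation at their crossing says that the value of
the gate bar is a triple consistent with the gate, and that the value of
the variable bar is its $i$-th entry. All other crossings carry the trivial
relation $\Sigma\times\Sigma$.

A variable can be led out to any side. Tie a horizontal bar in a fresh row
to it by the equality relation, and continue with at most two more bars,
using equality at the turns and the trivial relation elsewhere. We leave
empty rows and columns so that no end block is a crossing. In this way a
circuit with $n$ variables and $O(n)$ leads fits in a square of side
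$O(n)$, with the leads leaving in any prescribed order and opposite leads
aligned. The solutions correspond to the inputs of the circuit, and the
value of each bar is determined by the bars that cross it.

We use two circuits. The \emph{data circuit} has input $d$ and computes,
for each $q\in\Sigma^4$, the bit $c_q$ indicating that $d=q$. The
\emph{position circuit} has input $p$ and outputs two positions $p'$ and
$p''$, together with a bit $b_q$ for each $q\in\Sigma^4$.

Draw the data circuit in the lower left quarter of the square, and the
position circuit in the upper right quarter. Lead the bits of $(p,d_1)$,
$(p',d_2)$, $(p,d_3)$ and $(p'',d_4)$ to ports on the left, right, bottom
and top sides, with corresponding bits aligned on opposite sides. Outside
their own quarters, the leads run straight.

Lead the $c_q$ upward, to the right of the ports for $d_4$. Lead the $b_q$
leftward, below the left ports for $p$. In the upper left quarter these
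leads meet in nested L shapes and end just past the corners, so that there
$c_q$ crosses only $b_q$. Give this crossing the relation $c_q\le b_q$.

The solutions of this diagram correspond to the pairs $(p,d)$ with $b_d=1$.
Bars from different circuits cross in only two ways: a bit of $p$ crosses a
bit of $d_2$ or $d_4$, or $b_q$ crosses $c_q$.

\smallskip
\noindent\textbf{Step 3: The fixed point}
\smallskip

Given a Turing machine $\M$, take as position circuit the usual tableau
circuit \cite{Si} that simulates $n=2^{\lfloor\ell/3\rfloor}$ steps of $\M$
on the $2\ell$-bit word $p$, and read $p'$, $p''$ and the $b_q$ from the
final tape. This circuit is an $n\times n$ array of copies of a fixed
circuit that depends only on $\M$. It has $O(N^{2/3})$ variables, so it fits
when $\ell$ is large.

Let $R_p(\M)$ be the sets that the resulting diagram defines, or the empty
set if it does not fit. To compute $R_p(\M)$ one needs only the bars and
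the relation at the block containing $p$. The array is regular, so these
are found by arithmetic on the indices of rows and columns. Thus a single
algorithm computes $R_p(\M)$ from $\M$ and $p$, in time polynomial in
$\ell$ for each fixed $\M$.

By Kleene's recursion theorem \cite{Si}, there is a machine $\M$ that
obtains its own description, runs this algorithm, and prints $p+e_1$,
$p+e_2$ and the indicator vector of $R_p(\M)$. Its running time is
polynomial in $\ell$. Fix $\ell$ so large that this time is less than $n$
and the diagram fits. Put $R_p=R_p(\M)$, and let $\tau$ be the resulting
tile set. It is nonempty, since $0\in R_p$ in unused blocks.

\begin{proof}[Proof of Theorem~\ref{exist}]
For our choice of $\M$, we have $b_q=1$ exactly when $q\in R_p$. So the
solutions of the diagram correspond to the tiles $t\in\tau$, and the ports
spell out the four colors of $t$. Lemma~\ref{strands} gives the bijection
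$\Theta$ and property (B1).

The corner blocks are unused, and every other outer block is either unused
or the end of a port. So a corner tile of $\Theta(t')$ is determined by its
position, and any other boundary tile is determined by its position and its
outer color. This gives (B2). If $t\ne t'$, some port has different values,
and then all $64$ of its strands differ. This gives (B3).

For (B4), fix a position $p_0$, and let $F(t)$ be the tile of $\Theta(t)$
at $p_0$. It is determined by the values of the bars, at most two, through
the block of $p_0$. As a function of $t=(p,d)$, it therefore depends on
only one of the following:
\begin{itemize}
\item the position $p$;
\item the data $d$;
\item one bit of $p$ together with $d_2$ or $d_4$;
\item one pair $(c_q,b_q)$.
\end{itemize}
In the first three cases $F$ is even, by Lemma~\ref{even}. In the last
case, $c_q$ and $b_q$ are each even, and $c_q\le b_q$ on every tile. The
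numbers of tiles with $c_q=1$ and with $b_q=1$ then determine how often
each of $(0,0)$, $(0,1)$ and $(1,1)$ occurs. So $F$ is again even.

If $t_0$ is a tile with position $p_0$, the number of copies of $t_0$ in
$\Theta^2(t)$ is the number of tiles $t'$ in $\Theta(t)$ with $F(t')=t_0$.
Since $F$ is even, this number does not depend on $t$.
\end{proof}

\end{document}
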